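\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Noncommutative Burkholder--Gundy inequality]{On the best constant in the noncommutative Burkholder--Gundy inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Bellman function of operator variables and use it to show that, for $p\geq 3$, the best constant in the Burkholder--Gundy inequality of Pisier and Xu is $p-1$. The same constant is optimal for noncommutative differentially subordinate martingales when $p\geq 3$, and it fails for them whenever $2<p<3$.
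\end{abstract}

\maketitle

\section{Introduction}

Let $g=(g_n)_{n\geq 0}$ be a martingale, with differences $dg_0=g_0$ and $dg_k=g_k-g_{k-1}$. Its square function is given by
$$ S_n(g)=\Big(\sum_{k=0}^n |dg_k|^2\Big)^{1/2}.$$
Paley \cite{P}, for Haar series, and Burkholder \cite{Bu0}, in general, proved that $g_n$ and $S_n(g)$ have comparable $L^p$ norms when $1<p<\infty$. Sharp constants came later. Say that $g$ is \emph{differentially subordinate} to a martingale $f$ if
\begin{equation}\label{sub}
 |dg_k|^2\leq |df_k|^2,\qquad k=0,\,1,\,2,\,\ldots.
\end{equation}
Burkholder \cite{Bu1,Bu2} showed that for $p\geq 2$ and Hilbert-space-valued martingales,
\begin{equation}\label{classical}
 \|g_n\|_p\leq (p-1)\|f_n\|_p\quad\mbox{under \eqref{sub}},\qquad\quad \|g_n\|_p\leq (p-1)\|S_n(g)\|_p,
\end{equation}
and that neither constant can be lowered, even for real martingales. The proof is based on the special function $(|x|+|y|)^{p-1}((p-1)|y|-|x|)$. A dual function was introduced by Nazarov, Treil and Volberg (see \cite{NT}) and computed by Ba\~nuelos and Os\c ekowski \cite{BO}, who expected that explicit formulas of this kind would lead to better operator bounds. The problem they had in mind, the norm of the Beurling--Ahlfors operator, has since been solved \cite{A}.

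A basic question remains when the values of the martingales are operators. Let $\M$ be a semifinite von Neumann algebra and put $|x|^2=x^*x$. There are now two square functions, $S_n(g)$ and $S_n(g^*)$, and the theorem of Pisier and Xu \cite{PX} asserts that
\begin{equation}\label{BG}
 \|g_n\|_p\leq \beta_p\max\big\{\|S_n(g)\|_p,\|S_n(g^*)\|_p\big\},\qquad 2\leq p<\infty.
\end{equation}
The condition \eqref{sub} also makes sense, as an operator inequality. It is the weakest of the forms of subordination introduced by Jiao, Os\c ekowski and Wu \cite{JOW1}, who proved the corresponding $L^p$ bound for self-adjoint martingales and $p\geq 2$. For general martingales we consider the inequality
\begin{equation}\label{DS}
 \|g_n\|_p\leq C_p\max\big\{\|f_n\|_p,\|h_n\|_p\big\},\qquad 2\leq p<\infty,
\end{equation}
in which $g$ is differentially subordinate to $f$ and $g^*$ is differentially subordinate to $h$. Throughout, $\beta_p$ and $C_p$ are the least constants that work for all algebras and all filtrations.

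The growth of the constants in these inequalities is known to be linear in $p$: see Randrianantoanina \cite{R1,R2} and Junge and Xu \cite{JX} for square functions, and Jiao, Os\c ekowski and Wu \cite{JOW2} for self-adjoint subordinate martingales. The proofs replace stopping times by Cuculescu's projections, and numerical factors are lost on the way. Best constants have recently been studied for the dual Doob inequality \cite{SZ}, for the Burkholder--Rosenthal inequality \cite{JOWZ} and for the noncommutative Hilbert transform \cite{L}. As far as we know, however, neither $\beta_p$ nor $C_p$ has been determined for any $p>2$. We determine both of them for all $p\geq 3$.

The tool is the following Bellman function. Suppose that $\tau$ is a finite trace on $\M$. For a self-adjoint $X$ and a positive $\Pi$, let
\begin{equation}\label{defB}
 \B(X,\Pi)=\sup_{K\geq 0}\tau\big[3K\Pi-(K-X)_+^3-X^3\big].
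\end{equation}
This function does not depend on $p$. It leads to our main result.

\begin{theorem}\label{mainthm}
For every $3\leq p<\infty$ we have $\beta_p=C_p=p-1$.
\end{theorem}

Thus both inequalities in \eqref{classical} hold for operators with no loss at all. Since $\beta_2=C_2=1$ by orthogonality, one might expect the same for $2<p<3$. This is false.

\begin{theorem}\label{failthm}
We have $C_p>p-1$ for every $2<p<3$, and $\beta_p>p-1$ for every $2<p<(1+\sqrt{17})/2=2.56\ldots$. In both cases the counterexamples are classical martingales with values in Hermitian matrices.
\end{theorem}

So $p=3$ is the exact threshold for differential subordination. We have not found the values of the constants for $2<p<3$, nor the exact threshold for \eqref{BG}.

We record two further results. The first is the dual form of \eqref{BG}. In the commutative case it reduces to Burkholder's sharp bound $\|S_n(f)\|_q\leq (q-1)^{-1}\|f_n\|_q$ from \cite{Bu2}, so its constant is optimal.

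\begin{corollary}\label{dual}
If $1<q\leq 3/2$ and $f$ is a martingale in $L^q(\M)$, then
$$ \inf\bigg\{\Big\|\Big(\sum_{k=0}^n|u_k|^2\Big)^{1/2}\Big\|_q+\Big\|\Big(\sum_{k=0}^n|v_k^*|^2\Big)^{1/2}\Big\|_q\bigg\}\leq \frac{\|f_n\|_q}{q-1},$$
the infimum being taken over all decompositions $df_k=u_k+v_k$ in $L^q(\M)$.
\end{corollary}

The second is a sharp exponential form of the noncommutative John--Nirenberg inequality of Junge and Musat \cite{JM}. The bound is the one found by Slavin and Vasyunin \cite{SV} for functions on an interval. Here $\cE_k$ denotes the $k$-th conditional expectation of the filtration.

\begin{theorem}\label{JN}
Let $\tau(1)=1$ and let $g$ be a self-adjoint martingale such that $g_0=0$ and $\cE_k\big[(g_n-g_{k-1})^2\big]\leq 1$ for $1\leq k\leq n$. Then
$$ \tau\big(e^{\lambda g_n}\big)\leq \frac{e^{-\lambda}}{1-\lambda},\qquad 0<\lambda<1,$$
and this is best possible for each $\lambda$.
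\end{theorem}

Let us comment on the method. For numbers $X=x$ and $\Pi=y^2$, $y\geq0$, the function \eqref{defB} equals
\begin{equation}\label{defb}
 b(x,y)=(x+y)_+^2(2y-x).
\end{equation}
For $x\geq 0$ and $p>3$, the integral $\int_0^\infty b(x-a,y)a^{p-4}\,da$ is a multiple of Burkholder's function. The idea of obtaining special functions as integrals of simpler ones is classical (see \cite{Ose}). So is the use of local convexity in the variables $(x,y^2-x^2)$ on a non-convex domain (see \cite{SV}). What is new is the extension \eqref{defB} of $b$ to operators. It keeps the local convexity, because it is a supremum of functions which are affine up to an error of third order. It also satisfies the right majorization, which we deduce from the operator concavity of the square root. No stopping times or interpolation are needed.

The paper is arranged as follows. Section 2 fixes the notation and collects the elementary properties of $\B$. In Section 3 we show that $\B$ increases along martingales, and obtain Theorem \ref{JN}. Theorem \ref{mainthm} and Corollary \ref{dual} are proved in Section 4, and the examples for Theorem \ref{failthm} are constructed in Section 5.

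\section{A variational formula}

We begin with the setting; see \cite{PX} for background. Let $\tau$ be a normal, semifinite, faithful trace on $\M$, and let $L^p=L^p(\M)$ carry the norm $\|x\|_p=(\tau|x|^p)^{1/p}$. Its positive cone is denoted by $L^p_+$. A filtration is an increasing sequence $(\M_n)_{n\geq 0}$ of unital von Neumann subalgebras on which $\tau$ is semifinite, and $\cE_n$ is the trace-preserving conditional expectation onto $\M_n$. A martingale in $L^p$ is a sequence $g_n\in L^p(\M_n)$ such that $\cE_{n-1}g_n=g_{n-1}$.

From here until Step 2 of the proof of Theorem \ref{mainthm}, we assume that $\tau(1)<\infty$. In \eqref{defB} we take $X=X^*\in L^3$ and $\Pi\in L^{3/2}_+$, and $K$ runs over $L^3_+$.

By the inequalities of H\"older and Young, any self-adjoint $A\in L^3$ and any $Q\in L^{3/2}_+$ satisfy
\begin{equation}\label{young}
 3\tau(AQ)\leq 3\tau(A_+Q)\leq \tau\big(A_+^3\big)+2\tau\big(Q^{3/2}\big),
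\end{equation}
with equality throughout when $Q=A_+^2$. This has two consequences. If $A\leq A'$, then
\begin{equation}\label{mono}
 \tau\big(A_+^3\big)\leq \tau\big((A')_+^3\big),
\end{equation}
as we see by applying \eqref{young} to $A'$ and $Q=A_+^2$. If $\cE$ is a trace-preserving conditional expectation, then the choice $Q=(\cE A)_+^2$ gives
\begin{equation}\label{jensen}
 \tau\big((\cE A)_+^3\big)\leq \tau\big(A_+^3\big).
\end{equation}

\begin{lemma}\label{propB}
(i) The function $\B$ is finite and nondecreasing in $\Pi$. For every $Q\in L^{3/2}$ with $Q\geq \Pi$,
$$ \B(X,\Pi)\leq \tau\big[2Q^{3/2}+3XQ-X^3\big].$$

(ii) If $Y\in L^3_+$ is a Borel function of $X$, then $\B(X,Y^2)=\tau\, b(X,Y)$.

(iii) Suppose that $X$ and $\Pi$ are affiliated with a unital von Neumann subalgebra $\N$. Then the supremum in \eqref{defB} may be restricted to those $K\in L^3_+(\N)$ which satisfy $K\geq X$.
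\end{lemma}

\begin{proof}
(i) Monotonicity is clear. For $K\geq 0$, \eqref{young} yields
$$ 3\tau(K\Pi)\leq 3\tau\big((K-X)Q\big)+3\tau(XQ)\leq \tau\big[(K-X)_+^3+2Q^{3/2}+3XQ\big].$$
This proves the upper bound, and hence finiteness.

(ii) For $x\in\R$ and $y\geq 0$, put $k=(x+y)_+$ and $r=\max\{y,-x\}$. Considering the two possible signs of $x+y$, we find that
\begin{equation}\label{scalar}
 r+x=k,\qquad 3ky^2-(k-x)_+^3-x^3=b(x,y)=2r^3+3xr^2-x^3.
\end{equation}
It remains to take $K=(X+Y)_+$ in \eqref{defB} and $Q=\max\{Y,-X\}^2$ in (i).

(iii) Let $\cE$ be the conditional expectation onto $\N$. By \eqref{jensen}, replacing $K$ with $\cE K$ does not decrease the trace in \eqref{defB}. Next, given $K\in L^3_+(\N)$, let $K'=K+(X-K)_+$. Then $K'\geq K$ and $K'-X=(K-X)_+\geq 0$. Passing from $K$ to $K'$ does not decrease the first term in \eqref{defB} and leaves the other two unchanged.
\end{proof}

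\section{Monotonicity along martingales}

Let $(X_n)$ be a self-adjoint martingale in $L^3$ and let $\Pi_n\in L^{3/2}_+(\M_n)$. We call the sequence $(X_n,\Pi_n)$ \emph{admissible} if the following holds for all $n\geq 1$:
\begin{itemize}
\item[(I)] $\cE_{n-1}\Pi_n-\Pi_{n-1}\geq \cE_{n-1}\big(dX_n^2\big)$;
\item[(II)] $(1-t)\Pi_{n-1}+t\Pi_n\geq t(1-t)\,dX_n^2$ for all $t\in[0,1]$.
\end{itemize}
The simplest example is $\Pi_n=S_n(X)^2$. Only the differences of $X$ enter these conditions, so $(\pm X_n-a,\Pi_n)$ is then admissible as well, for any $a\in\R$.

\begin{theorem}\label{auxth}
If $(X_n,\Pi_n)$ is admissible, then $n\mapsto\B(X_n,\Pi_n)$ is nondecreasing.
\end{theorem}

\begin{proof}
Fix $n\geq 1$ and put
$$ H=dX_n,\qquad L=\big(\Pi_n-X_n^2\big)-\big(\Pi_{n-1}-X_{n-1}^2\big).$$
Then $\cE_{n-1}H=0$, and $\cE_{n-1}L\geq 0$ by (I). For $t\in[0,1]$, let
$$ X(t)=X_{n-1}+tH,\qquad \Pi(t)=(1-t)\Pi_{n-1}+t\Pi_n-t(1-t)H^2.$$
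By (II) we have $\Pi(t)\geq 0$, so $F(t)=\B(X(t),\Pi(t))$ is well defined. We must show that $F(1)\geq F(0)$.

\smallskip

\noindent\emph{Step 1. Affine functions.} Since $X(t)^2=(1-t)X_{n-1}^2+tX_n^2-t(1-t)H^2$, we have $\Pi(t)-X(t)^2=\Pi_{n-1}-X_{n-1}^2+tL$. Hence for each $K\in L^3_+$ the function
$$ \ell_K(t)=\tau\big[3K\big(\Pi(t)-X(t)^2\big)+3K^2X(t)-K^3\big]$$
is affine, with slope $3\tau(KL+K^2H)$. We have $(K-X)_+^3=(K-X)^3+(X-K)_+^3$ and, by the trace property, $\tau\big((K-X)^3\big)=\tau[K^3-3K^2X+3KX^2-X^3]$. Therefore
$$ F(t)=\sup_{K\geq 0}\Big\{\ell_K(t)-\tau\big((X(t)-K)_+^3\big)\Big\}.$$
By Lemma \ref{propB} (iii), for each $s\in[0,1]$,
\begin{equation}\label{touch}
 F(s)=\sup\big\{\ell_K(s):K\geq 0,\ K\geq X(s)\big\}.
\end{equation}
If $K$ is as in \eqref{touch}, then $X(t)-K\leq (t-s)H$. Thus \eqref{mono} implies
\begin{equation}\label{cubic}
 F(t)\geq \ell_K(t)-\|H\|_3^3\,|t-s|^3,\qquad t\in[0,1].
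\end{equation}

\noindent\emph{Step 2. Summation.} Fix an integer $m\geq 2$, and write $F_j=F(j/m)$ and $\varepsilon=\|H\|_3^3/m^3$. Take $s=j/m$, add the inequalities \eqref{cubic} for $t=s\pm 1/m$, and use \eqref{touch}. We obtain
$$ F_{j+1}+F_{j-1}\geq 2F_j-2\varepsilon,\qquad 1\leq j\leq m-1.$$
For $s=0$, Lemma \ref{propB} (iii) allows us to restrict \eqref{touch} to $K\in L^3_+(\M_{n-1})$. For such $K$ the slope of $\ell_K$ is $3\tau(K\cE_{n-1}L)\geq 0$, so \eqref{cubic} gives $F_1\geq F_0-\varepsilon$. By induction, $F_{j+1}-F_j\geq -(2j+1)\varepsilon$ for $0\leq j\leq m-1$. Summing over $j$, we get
$$ F(1)-F(0)\geq -m^2\varepsilon=-\|H\|_3^3/m,$$
and we let $m\to\infty$.
\end{proof}

When the terminal value of $\Pi$ is a scalar, nothing more is needed, and this is the situation in the John--Nirenberg inequality.

\begin{proof}[Proof of Theorem \ref{JN}]
For $0\leq k\leq n$, put $\Pi_k=1-\cE_k[(g_n-g_k)^2]$. For $k\geq 1$ we have
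$$ \Pi_k-dg_k^2=1-\cE_k\big[(g_n-g_{k-1})^2\big]\geq 0.$$
This shows that $g$ is bounded. Applying $\cE_{k-1}$ gives $\Pi_{k-1}\geq 0$ and equality in (I), and (II) follows from $\Pi_k\geq dg_k^2$. Since $\Pi_n=1$, Theorem \ref{auxth} and Lemma \ref{propB} yield
$$ \tau\, b(g_n-a,1)=\B(g_n-a,\Pi_n)\geq \B(-a,\Pi_0)\geq b(-a,0),\qquad a\in\R.$$
We multiply this by $e^{\lambda a}$ and integrate. By \eqref{defb},
$$ \int_\R b(x-a,y)e^{\lambda a}\,da=6\lambda^{-4}(\lambda y-1)e^{\lambda(x+y)},$$
so the result is $(1-\lambda)e^\lambda\tau(e^{\lambda g_n})\leq 1$.

To see that this is sharp, let $\xi$ be a standard exponential variable and let $0<\delta<1$. Let $g_k$ be the conditional expectation of $(\xi-1)/\sqrt{1+\delta^2}$ given $\min\{\lfloor\xi/\delta\rfloor,k\}$. The hypothesis holds by the lack of memory of $\xi$. Letting $n\to\infty$ and then $\delta\to 0$, we approach $\E e^{\lambda(\xi-1)}=e^{-\lambda}/(1-\lambda)$.
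\end{proof}

\section{Proof of $\beta_p=C_p=p-1$ for $p\geq 3$}

In this section $p\geq 3$ is fixed and $q=p/(p-1)$. We need to bound $\B$ from above by an expression in which $X$ and $\Pi$ are separated, and this takes two lemmas. For $A,B\in L^{3/2}_+$, let
$$ \cD(A,B)=\tau\big[2A^{3/2}-3AB^{1/2}+B^{3/2}\big].$$
The first lemma is a familiar type of statement about Bregman divergences; we include the proof.

\begin{lemma}\label{breg}
For $A,B,\Lambda\in L^{3/2}_+$ we have $0\leq \cD(A+\Lambda,B+\Lambda)\leq \cD(A,B)$.
\end{lemma}

\begin{proof}
The left inequality follows from \eqref{young}. The square root is continuous from $L^{3/2}_+$ to $L^3$ (see \cite{Ri}), so in the proof of the right inequality we may assume that $A$, $B$, $\Lambda$ are bounded and invertible. The derivative of $\varphi(A)=2\tau(A^{3/2})$ at $B$ is the functional $H\mapsto 3\tau(B^{1/2}H)$, and hence
$$ \cD(A,B)=\varphi(A)-\varphi(B)-\varphi'(B)(A-B).$$
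Since the square root is operator concave, the function
$$ G(A)=\varphi(A+\Lambda)-\varphi(A)=3\int_0^1\tau\big[\Lambda(A+t\Lambda)^{1/2}\big]\,dt$$
is concave. Therefore $G(A)-G(B)-G'(B)(A-B)\leq 0$, which is the claim.
\end{proof}

For $a,t\geq 0$, define
$$ \Phi_a(t)=(t-a)_+^2(2t+a),\qquad \Theta_a(t)=(t-a)_+^2\big(pa-(p-3)t\big).$$

\begin{lemma}\label{majlem}
For any $a\geq 0$, any self-adjoint $X\in L^3$ and any $\Pi\in L^{3/2}_+$,
\begin{equation}\label{maj}
 p^2\big[\B(X-a,\Pi)+\B(-X-a,\Pi)\big]\leq \tau\Phi_a\big(p\Pi^{1/2}\big)-\tau\Phi_a(q|X|)+p\,\tau\Theta_a(q|X|).
\end{equation}
\end{lemma}

\begin{proof}
The argument has three parts.

\smallskip

\noindent\emph{Step 1. Functions of $X$.} Introduce the commuting operators
$$ X^{\pm}=\pm X-a,\qquad s=\max\{a,q|X|\},\qquad y=s/p,\qquad r^\pm=\max\{y,-X^\pm\}.$$
We claim that
\begin{equation}\label{sums}
 (X^++y)_++(X^-+y)_+=s-a,\qquad b(X^+,y)+b(X^-,y)=\Theta_a(q|X|)/p.
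\end{equation}
By functional calculus and symmetry, it is enough to check this when $X=x$ is a nonnegative number. We have $y=\max\{a/p,x/(p-1)\}\leq x+a$, so the terms containing $X^-$ vanish. If $qx\leq a$, then $X^++y=x-a/q\leq 0$, and both sides of each identity are zero. If $qx>a$, then $x=(p-1)s/p$. Hence $X^++y=s-a$ and $2y-X^+=a-(p-3)s/p$, which gives \eqref{sums}.

\smallskip

\noindent\emph{Step 2. The choice of $Q$.} Put $z=\max\{a,p\Pi^{1/2}\}$ and $P=z^2/p^2$. These are functions of $\Pi$, and $P\geq \Pi$. Let
$$ Q^\pm=P+\Lambda^\pm,\qquad\mbox{where}\quad \Lambda^\pm=(r^\pm)^2-y^2\geq 0.$$
Then $Q^\pm\geq \Pi$ and $Q^\pm-(r^\pm)^2=P-y^2$. By Lemma \ref{propB} (i) and the definition of $\cD$,
\begin{align*}
 \B(X^\pm,\Pi)&\leq \tau\big[2(Q^\pm)^{3/2}+3X^\pm Q^\pm-(X^\pm)^3\big]\\
 &=\cD\big(Q^\pm,(r^\pm)^2\big)+3\tau\big[(r^\pm+X^\pm)(P-y^2)\big]\\
 &\qquad +\tau\big[2(r^\pm)^3+3X^\pm(r^\pm)^2-(X^\pm)^3\big]\\
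 &\leq \cD(P,y^2)+3\tau\big[(X^\pm+y)_+(P-y^2)\big]+\tau\, b(X^\pm,y).
\end{align*}
The last line uses Lemma \ref{breg}, with $\Lambda=\Lambda^\pm$, and the identities \eqref{scalar}.

\smallskip

\noindent\emph{Step 3. Cancellation of the mixed terms.} We add the two estimates and apply \eqref{sums}. Since $\cD\geq 0$, we may also replace $2\cD(P,y^2)$ by $p\cD(P,y^2)$. Thus
$$ \B(X^+,\Pi)+\B(X^-,\Pi)\leq p\cD(P,y^2)+3\tau\big[(s-a)(P-y^2)\big]+\tau\Theta_a(q|X|)/p.$$
After multiplication by $p^2$, the first two terms on the right become
$$ \tau\big[2z^3-3z^2s+s^3\big]+3\tau\big[(s-a)(z^2-s^2)\big]=\tau\big[2z^3-3az^2\big]-\tau\big[2s^3-3as^2\big].$$
For $t\geq a$ we have $\Phi_a(t)=2t^3-3at^2+a^3$. Hence the last expression equals $\tau\Phi_a(z)-\tau\Phi_a(s)=\tau\Phi_a(p\Pi^{1/2})-\tau\Phi_a(q|X|)$, and \eqref{maj} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} and Corollary \ref{dual}]
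Since \eqref{classical} is sharp for real martingales, both $\beta_p$ and $C_p$ are at least $p-1$. We prove the upper bounds in four steps.

\smallskip

\noindent\emph{Step 1. Admissible sequences.} Let $(X_k,\Pi_k)$ be admissible, with $X_k\in L^p$, $\Pi_k\in L^{p/2}$ and $X_0^2\leq \Pi_0$. We claim that
\begin{equation}\label{adm}
 \|X_n\|_p\leq (p-1)\big\|\Pi_n^{1/2}\big\|_p.
\end{equation}
For $a\geq 0$, Theorem \ref{auxth} and Lemma \ref{propB} give
$$ \B(\pm X_n-a,\Pi_n)\geq \B(\pm X_0-a,X_0^2)=\tau\, b(\pm X_0-a,|X_0|)\geq 0,$$
because $2|x|\mp x+a\geq 0$. By \eqref{maj}, it follows that
\begin{equation}\label{levels}
 \tau\Phi_a(q|X_n|)\leq \tau\Phi_a\big(p\Pi_n^{1/2}\big)+p\,\tau\Theta_a(q|X_n|),\qquad a\geq 0.
\end{equation}
If $p=3$, we take $a=0$; then $\Phi_0(t)=2t^3$ and $\Theta_0=0$. If $p>3$, we integrate \eqref{levels} against $a^{p-4}\,da$. By homogeneity, $\int_0^\infty\Phi_a(t)a^{p-4}\,da$ and $\int_0^\infty|\Theta_a(t)|a^{p-4}\,da$ are finite positive multiples of $t^p$, so Fubini's theorem applies. Furthermore,
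$$ \int_0^\infty\Theta_a(t)a^{p-4}\,da=-\int_0^t\frac{d}{da}\Big[(t-a)^3a^{p-3}\Big]\,da=0.$$
In both cases we arrive at $q\|X_n\|_p\leq p\|\Pi_n^{1/2}\|_p$, which is \eqref{adm}.

\smallskip

\noindent\emph{Step 2. Self-adjoint subordinate martingales.} From now on, $\tau$ is only semifinite. Let $X$, $Y$ be martingales in $L^p$ such that $X$ is self-adjoint and differentially subordinate to $Y$. Given a projection $e\in\M_0$ of finite trace, consider the algebra $e\M e$ with the filtration $(e\M_ke)$, and put
$$ X_k'=eX_ke,\qquad \Pi_k=|Y_ke|^2.$$
We have $(dX_k')^2\leq e\,dX_k^2\,e\leq |dY_ke|^2$ for all $k\geq 0$. In particular, $(X_0')^2\leq\Pi_0$. The conditions (I) and (II) now follow from the identities
\begin{align*}
 \cE_{k-1}\Pi_k-\Pi_{k-1}&=\cE_{k-1}|dY_ke|^2,\\
 (1-t)\Pi_{k-1}+t\Pi_k&=|(Y_{k-1}+t\,dY_k)e|^2+t(1-t)|dY_ke|^2.
\end{align*}
By \eqref{adm}, $\|eX_ne\|_p\leq (p-1)\|Y_ne\|_p\leq (p-1)\|Y_n\|_p$. As $\tau$ is semifinite on $\M_0$, we can let $e$ increase to $1$. Then $eX_ne\to X_n$ in $L^p$, and so $\|X_n\|_p\leq (p-1)\|Y_n\|_p$.

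\smallskip

\noindent\emph{Step 3. The bound $C_p\leq p-1$.} Let $f$, $g$, $h$ be as in \eqref{DS}. In $M_2\otimes\M$, the martingales
$$ X_k=\begin{pmatrix}0&g_k^*\\ g_k&0\end{pmatrix},\qquad Y_k=\begin{pmatrix}f_k&0\\ 0&h_k\end{pmatrix}$$
satisfy $dX_k^2=\diag(|dg_k|^2,|dg_k^*|^2)\leq |dY_k|^2$. By Step 2,
$$ 2\|g_n\|_p^p\leq (p-1)^p\big(\|f_n\|_p^p+\|h_n\|_p^p\big).$$

\noindent\emph{Step 4. Square functions.} Put $\Delta_k=\cE_k-\cE_{k-1}$, with $\cE_{-1}=0$, and take any $c_0,\ldots,c_n\in L^p(\M)$. Let $e_{ij}$, $0\leq i,j\leq n$, be the matrix units. For $k\leq n$, define martingales in $M_{n+1}\otimes\M$ by
$$ g_k=e_{00}\otimes\sum_{j=0}^k\Delta_jc_j,\qquad f_k=\sum_{j=0}^ne_{j0}\otimes\cE_kc_j,\qquad h_k=\sum_{j=0}^ne_{j0}\otimes\cE_kc_j^*.$$
Then $|df_k|^2=e_{00}\otimes\sum_j|\Delta_kc_j|^2\geq |dg_k|^2$, and similarly $|dh_k|^2\geq |dg_k^*|^2$. Since conditional expectations are contractive, Step 3 gives
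\begin{equation}\label{seq}
 \Big\|\sum_{k=0}^n\Delta_kc_k\Big\|_p\leq (p-1)\max\bigg\{\Big\|\Big(\sum_{k=0}^n|c_k|^2\Big)^{1/2}\Big\|_p,\Big\|\Big(\sum_{k=0}^n|c_k^*|^2\Big)^{1/2}\Big\|_p\bigg\}.
\end{equation}
When $(c_k)$ is a martingale difference sequence, this says that $\beta_p\leq p-1$.

Finally, let $f$ be a martingale in $L^q(\M)$. By the duality of column and row spaces (see \cite{PX}), the infimum in Corollary \ref{dual} is the supremum of $|\sum_k\tau(c_k^*df_k)|$ over all $(c_k)$ for which the maximum in \eqref{seq} is at most $1$. We have
$$ \sum_{k=0}^n\tau(c_k^*df_k)=\tau\Big[\Big(\sum_{k=0}^n\Delta_kc_k\Big)^*f_n\Big],$$
so this supremum does not exceed $(p-1)\|f_n\|_q=(q-1)^{-1}\|f_n\|_q$.
\end{proof}

\section{Failure of the constant $p-1$ for $p<3$}

It remains to prove Theorem \ref{failthm}. The martingales in this section are defined on finite probability spaces, and their values are Hermitian operators of finite rank on $\ell^2$. Each of them is therefore a matrix-valued martingale, and $\tau=\E\tr$. We write $e_0,e_1,\ldots$ for the standard basis of $\ell^2$.

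Both examples exploit the same effect. The two matrices
\begin{equation}\label{push}
 \begin{pmatrix}1&\pm\eta\\ \pm\eta&0\end{pmatrix}
\end{equation}
have the same eigenvalues $\lambda$ and $1-\lambda$, where $\lambda>1$ and $\lambda(\lambda-1)=\eta^2$. Thus a centered step of small size $\eta$ raises the top eigenvalue by about $\eta^2$, with certainty. Half of the square of this step falls on a new coordinate, where it contributes only $O(\eta^p)$ to the $p$-th moment.

\begin{proof}[Proof of $C_p>p-1$ for $2<p<3$]
Let $V(X,Y)=\tr\big[|X|^p-(p-1)^p|Y|^p\big]$ and
$$ U(X,Y)=\sup\E V(g_n,f_n)\in(-\infty,\infty].$$
The supremum is taken over all $n$ and all martingale pairs with $(g_0,f_0)\equiv(X,Y)$ and $dg_k^2=df_k^2$ for $k\geq 1$. We identify a number $x$ with the operator $xe_0e_0^*$. The function $U$ has the following properties.
\begin{itemize}
\item[(i)] We have $U\geq V$ and $U(tX,\pm tY)=|t|^pU(X,Y)$ for real $t\neq 0$. Moreover, $U$ is invariant under simultaneous unitary conjugation of $X$ and $Y$.
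\item[(ii)] If $(H,H')$ is a centered random pair with finitely many values and $H^2=(H')^2$, then $U(X,Y)\geq \E U(X+H,Y+H')$.
\item[(iii)] We have $U(\diag(x,x'),\diag(y,y'))\geq U(x,y)+V(x',y')$.
\end{itemize}
Property (i) is immediate. For (ii), use $(H,H')$ as the first step and continue from each of its values with an arbitrary pair. For (iii), leave the second coordinate untouched.

Suppose that $C_p\leq p-1$. Then $0\geq 2U(\frac12,\frac12)\geq U(1,0)+V(0,1)$, so the number $u=U(1,0)$ is finite. Also $u\geq V(1,0)=1$.

Let $0<(p-1)y<x$ and $s=x+y$. The point $(x,y)$ lies on the segment of slope $-1$ joining $(s,0)$ to $(s-s/p,s/p)$, and $V$ vanishes at the second endpoint. By (i) and (ii),
$$ U(x,y)\geq \Big(1-\frac{py}{s}\Big)us^p=u\,(x+y)^{p-1}\big(x-(p-1)y\big).$$
Now start from $(1,0)$. Move the first variable to \eqref{push} and the second to $\pm\diag(\eta,\eta)$, with a common random sign. The two increments have the same square. Since $\lambda=1+\eta^2+O(\eta^4)$, we obtain for small $\eta>0$ that
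$$ u\geq U(\lambda,\eta)-(p-1)^p\eta^p\geq u\Big(1+p\eta^2-\frac{p(p-1)}{2}\eta^2+O(\eta^3)\Big)-(p-1)^p\eta^p.$$
The coefficient of $\eta^2$ is $up(3-p)/2>0$, while $\eta^p=o(\eta^2)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of $\beta_p>p-1$ for $2<p<(1+\sqrt{17})/2$]
Fix $\gamma\in(0,1/p)$, a small $\delta>0$ and a large integer $N$. Put
$$ m=1+\delta,\quad \lambda=1+(1-p\gamma)\delta,\quad \eta^2=\lambda(\lambda-1),\quad \rho=1-m^{-p},\quad \gamma_\delta=\frac{m-\lambda}{m^p-1},$$
and $x_k=m^{k-1}$. Note that $\gamma_\delta\to\gamma$ as $\delta\to 0$.

The martingale $g$ starts from $e_0e_0^*$ and evolves in at most $N$ rounds. At the beginning of round $k$, its value is supported on the span of $e_0,\ldots,e_{k-1}$ and has a unit eigenvector $v_k$ with eigenvalue $x_k$. The round consists of two steps.
\begin{itemize}
\item[(i)] Add $\pm\eta x_k(v_ke_k^*+e_kv_k^*)$, with a random sign. By \eqref{push}, the new value has a unit eigenvector $v_{k+1}$ with eigenvalue $\lambda x_k$.
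\item[(ii)] With probability $1-\rho$, add $(m-\lambda)x_kv_{k+1}v_{k+1}^*$. With probability $\rho$, add $-\gamma_\delta x_kv_{k+1}v_{k+1}^*$ and stop.
\end{itemize}
The choice of $\gamma_\delta$ makes the second step centered. The stopping in (ii) occurs in round $k$ with probability $\rho x_k^{-p}$, and then $(\lambda-\gamma_\delta)x_k$ is an eigenvalue of $g_{2N}$. Hence
$$ \|g_{2N}\|_p^p\geq N\rho(\lambda-\gamma_\delta)^p.$$

Let $T$ be the last round played, so that $\E x_T^p=(N-1)\rho+1$. We have
\begin{align*}
 S_{2N}(g)^2&\leq e_0e_0^*+\gamma_\delta^2x_T^2v_{T+1}v_{T+1}^*\\
 &\quad +\sum_{k\leq T}x_k^2\big(\eta^2v_kv_k^*+\delta^2v_{k+1}v_{k+1}^*\big)+\eta^2\sum_{k\leq T}x_k^2e_ke_k^*.
\end{align*}
The last sum is diagonal, so its Schatten $p/2$-norm can be computed directly. To the other terms we apply the triangle inequality. This shows that the Schatten $p/2$-norm of $S_{2N}(g)^2$ is at most $1+\sigma_\delta^2x_T^2$, where
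$$ \sigma_\delta^2=\gamma_\delta^2+\frac{\eta^2+\delta^2}{1-m^{-2}}+\frac{\eta^2}{\rho^{2/p}}\xrightarrow{\delta\to0}\gamma^2+\frac{1-p\gamma}{2}.$$
The third term tends to zero because $p>2$. Consequently,
$$ \|S_{2N}(g)\|_p^2\leq 1+\sigma_\delta^2(N\rho+1)^{2/p}.$$
Letting $N\to\infty$ and then $\delta\to 0$, we conclude that
$$ \beta_p^2\geq \frac{(1-\gamma)^2}{\gamma^2+(1-p\gamma)/2},\qquad 0<\gamma<1/p.$$
At $\gamma=1/p$ the right-hand side equals $(p-1)^2$, and its logarithmic derivative there is $p^2\big(\frac p2-\frac{2}{p-1}\big)$. This is negative when $p(p-1)<4$, that is, when $p<(1+\sqrt{17})/2$. For such $p$, any $\gamma$ slightly smaller than $1/p$ gives $\beta_p>p-1$.
\end{proof}

\end{document}
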